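# Weighted 3-Set Packing Below 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.4863-approximation for maximum weighted 3-set packing. The best previous ratio was $3/2+\varepsilon$, due to Wang, Yu and Yu, who improved the ratio 1.6908 of Tong and Xu. Our algorithm evolves a probability distribution on packings whose marginals stay proportional to a fractional solution. The same method gives a ratio strictly below $k/2$ for weighted $k$-set packing, for every $k\ge3$.

## 1. Introduction

In *weighted $k$-set packing* we are given a family $E$ of sets of size at most $k$, with nonnegative rational weights $w$. We seek a *packing* (a subfamily of pairwise disjoint sets) of maximum weight $\mathrm{OPT}$. An $\alpha$-approximation returns a packing of weight at least $\mathrm{OPT}/\alpha$. The known ratios for $k=3$ are as follows.

| Reference | Ratio |
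|---|---|
| Berman [1] | $2+\varepsilon$ |
| Neuwohner [10] | $2-1/63{,}700{,}992+\varepsilon$ |
| Thiery and Ward [15] | $1.786$ |
| Thiery [14] | $\sqrt3$ |
| Tong and Xu [16], October 2026 | $1.6908$ |
| Wang, Yu and Yu [17], November 2026 | $3/2+\varepsilon$ |
| **This paper** | **1.4863** |

For large $k$, Taziki and Zenklusen [13] obtained $(1-1/\sqrt3)k+O(\log k)$. Hu et al. [7] and Hajiaghayi and Mittal [5] then obtained $(1/4+o(1))k$. These bounds are asymptotic, and [5] cites $3/2+\varepsilon$ as the best ratio for $k=3$. For unit weights, Cygan [3] obtained $4/3+\varepsilon$.

The value $3/2$ is a barrier for the existing weighted methods. Local search with bounded exchanges cannot beat $k/2$, even for unit weights [8]. With general weights, neither can local search with logarithmic-size exchanges on any fixed power of the weights [11]. Wang, Yu and Yu also give an example limiting their two-phase framework to $3/2$.

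**Theorem 1.** For every fixed $\varepsilon_0>0$, weighted 3-set packing has a deterministic polynomial-time $\left(\frac{1079}{726}+\varepsilon_0\right)$-approximation. In particular, it has a $1.4863$-approximation.

The same ratio follows for weighted 3-dimensional matching, weighted triangle packing, and kidney exchange with cycles of length at most three. The method is not specific to $k=3$.

**Theorem 2.** For every fixed $k\ge3$, weighted $k$-set packing has a deterministic polynomial-time $\alpha_k$-approximation for some $\alpha_k<k/2$.

Theorem 2 is of interest only for small $k$, and we do not optimize $\alpha_k$. As in [16, 17], the running times have very large constant exponents.

### The idea

Let $k=3$ and let $x$ be a fractional perfect matching. We maintain a random packing $A$ with $\Pr(e\in A)=\tau x_e$ for all $e$, and try to increase $\tau$. The number $d$ of elements of a given set $e$ that $A$ covers has mean $3\tau$.

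We construct random bounded exchanges that remove each current set at rate 1. They can insert $e$ at rate $x_e$ times $\frac43,1,\frac23,\frac12$ when $d=0,1,2,3$, respectively. These four numbers equal $\frac{4-d}{3}+\frac16\mathbf 1[d=3]$. Hence $\tau$ can grow as long as, for every $e$,
$$\tau<\tfrac23+\tfrac1{12}\Pr(d=3).$$
Ignoring the last term gives the ratio $3/2$. We show that the exchanges themselves push $\Pr(d=3)$ up to a positive constant, for every set simultaneously.

We borrow several ideas. Tree-shaped exchanges appear in [8, 15, 17]. Maintaining a convex decomposition of a scaled fractional solution goes back at least to iterative packing [12]. Threshold cascades are familiar from [9]. The round-or-cut scheme is from [2] and is applied to set packing in [5]. The new ingredients are the exchange measure of Proposition 3 and the invariant on $\Pr(d=3)$.

## 2. Preliminaries

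Fix $k\ge3$. Constants in $O(\cdot)$ depend only on $k$.

**Reduction to perfect matchings.** Set aside empty sets, which can be added to any solution, and assume that some set remains. Pad every set to size exactly $k$ with private new elements. Take $k$ disjoint copies of this instance. For every element, add a set of weight zero consisting of its $k$ copies.

An optimal packing, repeated in each copy, extends to a *perfect matching*, meaning a packing that covers all elements. Conversely, a packing of weight $W$ in the new instance gives one of weight at least $W/k$ in the original. We may therefore assume that

- all sets have size exactly $k$;
- the ground set $V$ has $n\ge k^2$ elements;
- some optimal packing is a perfect matching.

Let $P\subseteq\mathbb R^E$ be the convex hull of the indicator vectors $\mathbf 1_O$ of perfect matchings. It is contained in
$$X=\Big\{x\ge0:\ \sum_{e\ni u}x_e=1\text{ for all }u\in V\Big\}.$$

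**Exchanges.** For a packing $A$ and $e\in E$, let $d_A(e)$ be the number of elements of $e$ covered by $A$.

An *exchange* for $A$ is a pair $(S,Y)\ne(\emptyset,\emptyset)$ in which $Y\subseteq E$ is a packing and $S\subseteq A$ contains every member of $A$ that meets a member of $Y$. It produces the packing $A'=(A\setminus S)\cup Y$. A set may be removed and reinserted. In all cases,
$$\mathbf 1[e\in A']-\mathbf 1[e\in A]=\mathbf 1[e\in Y]-\mathbf 1[e\in S].$$
An *$L$-exchange* has $|S|\le L$ and $|Y|\le kL$.

A *measure* $\lambda$ assigns nonnegative masses to exchanges; the total need not be 1. We write $\lambda(\mathcal E)$ for the mass of the exchanges with property $\mathcal E$.

**Standard tools.** We use polynomial-time linear programming, Brouwer's fixed-point theorem (in the analysis only), and the following two results.

- *Harris's inequality* [6]. For decreasing events in independent real random variables, the probability of the intersection is at least the product of the probabilities.
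- *The ellipsoid method* [4, Theorem 6.4.1]. Suppose a rational polyhedron is given by a strong separation oracle and a bound on the encoding length of each inequality in some description. Then one can find a point in it, or decide that it is empty, in oracle-polynomial time.

## 3. A measure on exchanges

Define the decreasing function
$$\bar c(0)=\tfrac43,\qquad \bar c(1)=1,\qquad \bar c(d)=\frac{d}{k(d-1)}\quad(2\le d\le k).$$

**Proposition 3.** For every $\varepsilon\in(0,\frac12)$ there is $L=L(k,\varepsilon)$ with the following property. Let $A$ be a packing and $O$ a perfect matching. For each $o\in O$ let $c_o\in[\frac1{4k},\bar c(d_A(o))]$. For $u\in V$, let $o_u$ be the member of $O$ containing $u$, and put
$$d_u=d_A(o_u),\qquad c_u=c_{o_u},\qquad \pi_u=\frac{c_u}{d_u-(d_u-1)c_u}.$$
Then there is a measure $\lambda$ on $L$-exchanges $(S,Y)$ for $A$ with $Y\subseteq O$ such that:

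**(a)** $\lambda(a\in S)=1$ for all $a\in A$, and $\lambda(o\in Y)=(1-\varepsilon)c_o$ for all $o\in O$.

**(b)** If $A$ covers $u$ and $v$ but not $z$, then $\Phi=\lambda(A'\text{ covers }u,v,z)$ satisfies

1. $\Phi\ge c_z-O(\varepsilon)$ if $d_z=0$;
2. $\Phi\ge c_z\pi_u\pi_v-O(\varepsilon)$ if $d_z\ge1$;
3. $\Phi\ge c_z(c_u+c_v-1)-O(\varepsilon)$ if $d_z=1$.

The rest of this section proves the proposition.

### 3.1 The cascade

Put $\eta=\varepsilon/2$. For $o\in O$, let $N(o)$ be the family of members of $A$ that meet $o$, and let $r_o=|N(o)|\le d_A(o)$. Let $O^+=\{o\in O:r_o\ge1\}$. For $o\in O^+$ define
$$\gamma_o=(1-\eta)c_o\in(0,1),\qquad \kappa_o=\frac{r_o(1-\gamma_o)}{\gamma_o},\qquad f_o(j)=\frac{j}{\kappa_o+j}.$$
Thus $\gamma_o=r_o/(\kappa_o+r_o)$ and $f_o(1)=\gamma_o/(r_o-(r_o-1)\gamma_o)$. Since $c_o\le\bar c(r_o)$, we have $(r_o-1)\gamma_o\le(1-\eta)r_o/k$. Consequently
$$(r_o-1)f_o(1)=\frac{r_o-1}{\kappa_o+1}\le\frac{1-\eta}{k-1}.\tag{1}$$

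Give each $o\in O^+$ an independent threshold $U_o$, uniform on $(0,1)$. The *cascade from a root* $\rho\in A$ starts with $S=\{\rho\}$ and $Y=\emptyset$. Whenever some $o\in O^+\setminus Y$ satisfies
$$U_o\le f_o(|N(o)\cap S|),$$
the set $o$ *fires*: we add $o$ to $Y$ and all of $N(o)$ to $S$. The cascade stops when no further set can fire.

The final pair $(S,Y)$ is an exchange. Since each $f_o$ is increasing, it does not depend on the firing order, and lowering thresholds can only enlarge $S$ and $Y$. Write $\Pr_\rho$ for its law and $G_\rho(a)=\Pr_\rho(a\in S)$.

**Lemma 4.** For $o\in O^+$,
$$\Pr\nolimits_\rho(o\in Y)=\frac1{\kappa_o+r_o}\sum_{b\in N(o)}G_\rho(b).$$

*Proof.* Condition on all thresholds except $U_o$. Run the cascade with $o$ forbidden to fire, and suppose it reaches $j$ members of $N(o)$. In the true cascade, $o$ fires with probability $f_o(j)$. If it fires, then $|N(o)\cap S|=r_o$; otherwise $|N(o)\cap S|=j$. The conditional mean of $|N(o)\cap S|$ is therefore
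$$\frac{jr_o+\kappa_oj}{\kappa_o+j}=(\kappa_o+r_o)f_o(j).$$
Take expectations. ∎

The next lemma says that $G_\rho$ is subharmonic away from the root.

**Lemma 5.** For $a\in A\setminus\{\rho\}$,
$$\sum_{o:\,a\in N(o)}\frac1{\kappa_o}\sum_{b\in N(o)}\big(G_\rho(a)-G_\rho(b)\big)\le0.$$

*Proof.* In this proof, $o$ and $o'$ range over the $m\le k$ members of $O$ that meet $a$. By Lemma 4,
$$\frac{\Pr_\rho(a\in S,\ o\notin Y)}{1-\gamma_o}=G_\rho(a)+\frac1{\kappa_o}\sum_{b\in N(o)}\big(G_\rho(a)-G_\rho(b)\big).$$
So it suffices to prove
$$\sum_o\frac{\Pr_\rho(a\in S,\ o\notin Y)}{1-\gamma_o}\le m\Pr\nolimits_\rho(a\in S).\tag{2}$$
We prove (2) conditionally on all thresholds except those of these $m$ sets.

Run the cascade with the $m$ sets forbidden to fire. It does not reach $a$. Suppose it reaches $j_o\le r_o-1$ members of $N(o)$, and put $q_o=1-f_o(j_o)$. The true cascade reaches $a$ exactly when $U_o\le f_o(j_o)$ for some $o$. This has probability $1-\prod_oq_o$.

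If $a\in S$ and $o\notin Y$, then $U_o>f_o(j_o+1)$, and $U_{o'}\le f_{o'}(j_{o'})$ for some $o'\ne o$. The term for $o$ in (2) is thus at most
$$\frac{\kappa_o+r_o}{\kappa_o+j_o+1}\Big(1-\prod_{o'\ne o}q_{o'}\Big).$$
Dropping subscripts, we have
$$\frac{\kappa+r}{\kappa+j+1}-q=\frac{(r-1)\kappa+rj}{(\kappa+j)(\kappa+j+1)}\le\frac{(r-1)(\kappa+2j)}{(\kappa+j)(\kappa+j+1)}\le\frac{r-1}{\kappa+1}\le\frac1{k-1}.$$
The first inequality holds because $j=0$ or $r\ge2$. The second follows from $j^2\ge j$, and the third from (1).

Finally, $1-\prod_{o'\ne o}q_{o'}\le\sum_{o'\ne o}(1-q_{o'})$. So the left side of (2) is at most
$$\sum_o\Big(q_o+\frac1{k-1}\Big)\Big(1-\prod_{o'\ne o}q_{o'}\Big)\le\sum_oq_o-m\prod_oq_o+\frac{m-1}{k-1}\sum_o(1-q_o)\le m\Big(1-\prod_oq_o\Big).\qquad∎$$

### 3.2 Weighting the roots

Call two members of $A$ *adjacent* if they lie in a common $N(o)$. Components and distances below refer to this graph.

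**Lemma 6.** There is $\nu\in[0,1]^A$ with $\sum_\rho\nu_\rho G_\rho(a)=1$ for all $a\in A$.

*Proof.* By Brouwer's theorem, some $\nu\in[0,1]^A$ satisfies
$$\nu_a=\max\Big\{0,\ 1-\sum_{\rho\ne a}\nu_\rho G_\rho(a)\Big\}\qquad\text{for all }a.$$
Let $R=\sum_\rho\nu_\rho G_\rho$. Since $G_a(a)=1$, we have $R(a)\ge1$, with equality whenever $\nu_a>0$.

Suppose $\max R>1$, and let $a$ be a maximizer. Then $\nu_a=0$, so $R$ satisfies the inequality of Lemma 5 at $a$. Every term in that inequality is nonnegative, so all neighbors of $a$ are maximizers too. Hence $\nu$ vanishes on the whole component of $a$. A cascade stays in the component of its root, so $R(a)=0$, a contradiction. ∎

Define the measure $M=\sum_\rho\nu_\rho\Pr_\rho$. Lemmas 4 and 6 give
$$M(a\in S)=1\quad(a\in A),\qquad M(o\in Y)=\gamma_o\quad(o\in O^+).\tag{3}$$

### 3.3 Covering three elements

**Lemma 7.** The measure $M$ satisfies bounds 2 and 3 of Proposition 3(b).

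*Proof.* Let $a_u\in A$ cover $u$. The exchange uncovers $u$ exactly on the event $B_u=\{a_u\in S,\ o_u\notin Y\}$. By (3), $M(B_u)=1-\gamma_{o_u}$. Define $B_v$ in the same way, and let $Z=\{o_z\in Y\}$. We must bound $M(Z\setminus(B_u\cup B_v))$ from below.

*Bound 2.* For a fixed root, the events $Z$, $\{U_{o_u}\le f_{o_u}(1)\}$ and $\{U_{o_v}\le f_{o_v}(1)\}$ are decreasing in the thresholds. The last two exclude $B_u$ and $B_v$. Harris's inequality applies whether or not $o_u,o_v,o_z$ are distinct. Summing over the roots with weights $\nu$ gives
$$M(Z\setminus(B_u\cup B_v))\ge\gamma_{o_z}f_{o_u}(1)f_{o_v}(1).$$
Since $r_{o_u}\le d_u$, we have $f_{o_u}(1)\ge\pi_u-O(\varepsilon)$, and likewise for $v$.

*Bound 3.* Here $N(o_z)=\{b\}$ for some $b$, so firing $o_z$ adds nothing to $S$. For each root, $S$ and $Y\setminus\{o_z\}$ are therefore independent of $U_{o_z}$. Also $Z=\{b\in S,\ U_{o_z}\le\gamma_{o_z}\}$. If $o_z\notin\{o_u,o_v\}$, then
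$$M(Z\setminus(B_u\cup B_v))\ge\gamma_{o_z}\big(M(b\in S)-M(B_u)-M(B_v)\big)=\gamma_{o_z}(\gamma_{o_u}+\gamma_{o_v}-1).$$
If $o_u=o_z$, then $Z$ already excludes $B_u$, so we may omit $B_u$ from this argument. That only improves the bound. The same applies to $v$. ∎

### 3.4 Bounding the size

**Lemma 8.** There is $L=L(k,\varepsilon)$ such that $M(a\in S,\ |S|>L)\le\eta/(4k)$ for all $a\in A$.

*Proof.* A *route* of length $i$ is a sequence $a_0,o_1,a_1,\dots,o_i,a_i$ in which the $a_l$ are distinct, the $o_l$ are distinct, and $a_{l-1},a_l\in N(o_l)$. Its weight is $\prod_lf_{o_l}(1)$, which is unchanged by reversal. There are at most $k$ choices for $o_1$ and at most $k-1$ for each later $o_l$. By (1), the routes of length $i$ starting at a given set have total weight at most $2(1-\eta)^i$.

Run the cascade by processing the members of $S$ one at a time. When we process the $j$-th member of $N(o)$ and $o$ has not yet fired, we test whether $U_o\le f_o(j)$. Conditionally on the past, this test succeeds with probability
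$$\frac{f_o(j)-f_o(j-1)}{1-f_o(j-1)}=\frac1{\kappa_o+j}\le f_o(1).$$
Every $b\in S$ is reached from $\rho$ along a route of successive successful tests. So $G_\rho(b)$ is at most the total weight of the routes from $\rho$ to $b$.

Let $T(s)=\sum_{i>s}2(1-\eta)^i$. Since $\nu\le1$, roots at distance more than $s$ from $a$ contribute at most $T(s)$ to $M(a\in S)$. A ball of radius $s$ has at most $k^{2s}$ members. A cascade leaves the ball of radius $s'$ around its root with probability at most $T(s')$. Hence
$$M(a\in S,\ |S|>k^{2s'})\le T(s)+k^{2s}T(s').$$
Choose $s$ large, then $s'$ large, and put $L=k^{2s'}$. ∎

*Proof of Proposition 3.* Modify $M$ in four steps.

1. Discard all exchanges with $|S|>L$. The remaining ones are $L$-exchanges. By Lemma 8, the mass of $\{o\in Y\}$ for $o\in O^+$ falls by at most $\eta/(4k)\le\eta c_o$. It now lies between $(1-\varepsilon)c_o$ and $c_o$.
2. Independently keep each $o\in Y$ with the probability that makes this mass exactly $(1-\varepsilon)c_o$. That probability is at least $1-\varepsilon$. Leave $S$ unchanged.
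3. For each $a\in A$, add mass to $(\{a\},\emptyset)$ until $\{a\in S\}$ again has mass 1.
4. For each $o\in O\setminus O^+$, give $(\emptyset,\{o\})$ mass $(1-\varepsilon)c_o$.

The resulting measure satisfies (a), and step 4 gives bound 1 of (b). The event in Lemma 7 is contained in $\{o_z\in Y\}$, so it loses $O(\varepsilon)$ mass in step 1. In step 2 it is affected only if $o_u$, $o_v$ or $o_z$ is dropped, which again costs $O(\varepsilon)$. This gives bounds 2 and 3. ∎

## 4. Rounding for $k=3$

Fix a small rational $\varepsilon>0$ and the corresponding $L$.

### 4.1 A linear system

For $t\in[0,1]$ define
$$c_t(d)=1-\frac d6+\frac t6\max\{2-d,0\}.$$
For $d=0,1,2,3$, its values are $1+\frac t3,\ \frac56+\frac t6,\ \frac23,\ \frac12$. Proposition 3 allows all of these. The parameter $t$ will let us keep the marginals exactly proportional to $x$. Also put
$$\theta=\frac{25}{288},\qquad H(0)=0,\quad H(1)=-\frac{50}{288},\quad H(2)=\frac{40}{288},\quad H(3)=-\frac32.$$

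Given a packing $A$, a vector $t\in[0,1]^E$ and $x\in X$, let
$$D_A(e)=\sum_{u\in e}\ \sum_{e'\ni u}x_{e'}\,d_A(e').$$
The system $\Sigma(A,t,x)$ asks for a measure $\lambda$ on the $L$-exchanges for $A$ such that, for all $a\in A$ and $e\in E$,
$$\lambda(a\in S)=1,\qquad \lambda(e\in Y)=(1-\varepsilon)\,c_{t_e}(d_A(e))\,x_e,\tag{4}$$
$$\sum_{(S,Y)}\lambda(S,Y)\Big(\mathbf 1[d_{A'}(e)\ge3]-\mathbf 1[d_A(e)\ge3]\Big)\ge H(d_A(e))-\theta\big(D_A(e)-3d_A(e)\big)-C\varepsilon.\tag{5}$$
This linear system has polynomial size. The vector $x$ appears only on the right-hand sides, and it appears affinely.

**Lemma 9.** There is an absolute integer constant $C\ge2$ such that $\Sigma(A,t,\mathbf 1_O)$ is feasible for all $A$, all $t$ and every perfect matching $O$.

*Proof.* Apply Proposition 3 with $c_o=c_{t_o}(d_A(o))$. Part (a) gives (4). Fix any $e\in E$ and write $D=D_A(e)=\sum_{u\in e}d_u$. We verify (5) up to an error $O(\varepsilon)$, which determines $C$.

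*Case $d_A(e)\le1$.* The left side of (5) is nonnegative. If $d_A(e)=0$, the right side is at most $-\theta D\le0$. If $d_A(e)=1$, then $D\ge1$ and the right side is at most $\theta(1-D)\le0$.

*Case $d_A(e)=3$.* By (a), the exchanges that uncover a given $u\in e$ have mass $1-(1-\varepsilon)c_u\le d_u/6+\varepsilon$. So the left side is at least $-D/6-3\varepsilon$. Since $D\le9$ and $\theta\le\frac16$, we have $-D/6\ge-\frac32-\theta(D-9)$, as required.

*Case $d_A(e)=2$.* Write $e=\{u,v,z\}$ with $z$ uncovered. Then $d_z\le2$ and $d_u,d_v\ge1$. The left side of (5) is the quantity $\Phi$ of Proposition 3(b). Suppressing the $O(\varepsilon)$ errors, we need
$$288\,\Phi\ge190-25D.$$
For $d_u=1,2,3$, the value $\pi_u$ is at least $\frac56,\frac12,\frac14$, respectively, and likewise for $v$.

- If $d_z=0$, bound 1 gives $288\,\Phi\ge288$.
- If $d_z=1$ and $D\le6$, bound 3 gives $288\,\Phi\ge288\cdot\frac56\big(1-\frac{d_u+d_v}6\big)=280-40D\ge190-25D$.
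- If $d_z=1$ and $D=7$, bound 2 gives $288\,\Phi\ge288\cdot\frac56\cdot\frac1{16}=15=190-25D$.
- If $d_z=2$, bound 2 gives $288\,\Phi\ge192\,\pi_u\pi_v$. Up to symmetry, the possibilities are in the following table.

| $(d_u,d_v)$ | (1,1) | (1,2) | (1,3) | (2,2) | (2,3) | (3,3) |
|---|---|---|---|---|---|---|
| $192\,\pi_u\pi_v$ is at least | 133 | 80 | 40 | 48 | 24 | 12 |
| $190-25D$ | 90 | 65 | 40 | 40 | 15 | −10 |

This covers all cases. ∎

### 4.2 Round or cut

Put $\tau^*=\frac{726}{1079}$ and $p^*=\frac{80}{1079}$.

**Proposition 10.** Given a rational $x\in X$, a deterministic polynomial-time algorithm returns one of the following:

- a linear inequality valid for $P$ and violated by $x$;
- an explicit distribution on packings with $\Pr(e\in A)=\tau x_e$ for all $e\in E$, where $\tau\ge\tau^*-(C+1)\varepsilon$.

*Proof.* We maintain numbers $\tau,p$ and a distribution $\mu$ on at most $2|E|+1$ packings such that
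$$\Pr\nolimits_\mu(e\in A)=\tau x_e,\qquad \Pr\nolimits_\mu(d_A(e)\ge3)\ge p\qquad\text{for all }e\in E.\tag{6}$$
Initially $\mu$ is concentrated on the empty packing and $\tau=p=0$. We allow $p$ to become negative. Let $\delta=1/n$. We perform $n\lceil1/\varepsilon\rceil$ rounds, each consisting of four steps.

**Step 1: choose the rates.** Fix $e$. Write $d=d_A(e)$ for $A\sim\mu$, and let $q=\Pr(d=3)\ge p$. By (6), each element is covered with probability $\tau$. Hence
$$\mathbb E\,d=3\tau,\qquad \mathbb E\max\{2-d,0\}=\Pr(d=1)+2\Pr(d=0)=2-3\tau+q.\tag{7}$$
As $t$ goes from 0 to 1, $\mathbb E\,c_t(d)$ therefore rises affinely from $1-\frac\tau2$ to $\frac43-\tau+\frac q6$. So we can choose $t_e\in[0,1]$ with
$$\mathbb E\,c_{t_e}(d)=I:=\max\Big\{1-\frac\tau2,\ \frac43-\tau+\frac p6\Big\}.$$
The number $I$ is at most $\frac43$ and does not depend on $e$.

**Step 2: solve or cut.** Solve $\Sigma(A,t,x)$ for each $A$ in the support of $\mu$. If some system is infeasible, a Farkas certificate gives an affine inequality that $x$ violates but that holds for every $x'$ for which $\Sigma(A,t,x')$ is feasible. By Lemma 9 this inequality is valid for $P$, and we return it. Otherwise, let $\lambda^A$ be the solutions.

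**Step 3: move.** By (4), the total mass of $\lambda^A$ is at most $|A|+\frac43\sum_ex_e\le n$. Define $\mu'$ as follows. Draw $A\sim\mu$, select and apply the exchange $(S,Y)$ with probability $\delta\lambda^A(S,Y)$, and keep $A$ with the remaining probability. By (4), $\Pr_{\mu'}(e\in A)=\tau'x_e$ for all $e$, where
$$\tau'=\tau+\delta\big((1-\varepsilon)I-\tau\big)\ \ge\ \tau+\delta\Big(\frac43-2\tau+\frac p6-2\varepsilon\Big).\tag{8}$$

Now average (5) over $\mu$. Every set $e'$ has $\mathbb E\,d_A(e')=3\tau$, so $\mathbb E\,D_A(e)=9\tau$ and the term containing $\theta$ vanishes. By (7),
$$\begin{aligned}288\,\mathbb E\,H(d)&=40-472q-90\Pr(d=1)-40\Pr(d=0)\\&\ge40-472q-90(2-3\tau+q)\\&=270\tau-140-562q.\end{aligned}$$
Therefore
$$\Pr\nolimits_{\mu'}(d_A(e)\ge3)\ge q+\delta\Big(\frac{270\tau-140-562q}{288}-C\varepsilon\Big).$$
The right side increases with $q$, because $\delta\le\frac19$. Since $q\ge p$, the distribution $\mu'$ satisfies (6) with $\tau'$ and
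$$p'=p+\delta\Big(\frac{270\tau-140-562p}{288}-C\varepsilon\Big).\tag{9}$$

**Step 4: compress.** Regard (6) for $(\tau',p')$ as a linear system in a probability vector on the support of $\mu'$. It is feasible and has $2|E|+1$ constraints besides nonnegativity. Replace $\mu$ by a basic feasible solution, and replace $(\tau,p)$ by $(\tau',p')$.

**Running time.** There are polynomially many rounds. The encoding lengths of $\tau$ and $p$ grow by a constant multiple of $\log n$ per round. The encoding length of the basic solution in Step 4 is polynomial in those of $x,\tau',p'$ alone. Thus all the linear programs have polynomial size.

**Convergence.** Direct substitution shows that
$$\frac43-2\tau^*+\frac{p^*}6=0,\qquad 270\tau^*-140-562p^*=0.$$
Let $\Delta=\max\{0,\tau^*-\tau,p^*-p\}$. By (8) and (9),
$$\tau^*-\tau'\le(1-2\delta)(\tau^*-\tau)+\tfrac\delta6(p^*-p)+2\varepsilon\delta\le(1-\delta)\Delta+C\varepsilon\delta,$$
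$$p^*-p'=\big(1-\tfrac{562}{288}\delta\big)(p^*-p)+\tfrac{270}{288}\delta(\tau^*-\tau)+C\varepsilon\delta\le(1-\delta)\Delta+C\varepsilon\delta.$$
Initially $\Delta\le1$. After $n\lceil1/\varepsilon\rceil$ rounds, $\Delta\le\exp(-1/\varepsilon)+C\varepsilon\le(C+1)\varepsilon$. ∎

## 5. Proof of Theorem 1

Choose $\varepsilon$ so small that $\beta=\tau^*-(C+1)\varepsilon$ is positive and $1/\beta\le\frac{1079}{726}+\varepsilon_0$. Scale the weights to integers. For an integer $W\ge0$, we describe a test that either finds a packing of weight at least $\beta W$ or proves that $\mathrm{OPT}<W$.

Run the ellipsoid method on $K=P\cap\{x:w\cdot x\ge W\}$. Since $P$ is a 0/1 polytope, $K$ is described by inequalities of polynomial encoding length. Answer each query $x$ as follows.

- If $x\notin X$ or $w\cdot x<W$, return a violated constraint.
- Otherwise apply Proposition 10. If it returns an inequality, pass that inequality on.
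- If it returns a distribution, stop. The expected weight is $\tau\,w\cdot x\ge\beta W$, so we output the heaviest packing in the support.

Every answer given is a valid separation for $K$, so the run takes polynomial time. If the ellipsoid method ends by producing a point of $K$, then Proposition 10 must return a distribution for that point, and we again obtain the packing. If it declares $K$ empty, then $\mathrm{OPT}<W$, because some optimal packing is a perfect matching.

Binary search between $0$ and $w(E)+1$ now finds an integer $W$ for which we hold a packing of weight at least $\beta W$ and know that $\mathrm{OPT}<W+1$. This packing has weight at least $\beta\,\mathrm{OPT}$. Finally, $1079/726=1.48622\ldots<1.4863$. ∎

## 6. Proof of Theorem 2

We repeat Sections 4 and 5 with cruder parameters. Let
$$b(0)=\frac4k,\qquad b(1)=\frac3k,\qquad b(d)=\frac{d}{k(d-1)}\quad(2\le d\le k).$$
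Then $\frac1k\le b(d)\le\min\{\frac4k,\bar c(d)\}$ and $b(d)\ge\frac{4-d}k+\frac1{2k}\mathbf 1[d\ge3]$. Use the rates $c_t(d)=t\,b(d)$ with $t\in[\frac14,1]$.

In (5), take $\theta=0$ and
$$H(0)=H(1)=0,\qquad H(2)=\varphi:=\frac1{64k^5},\qquad H(d)=-3\quad(d\ge3).$$
The analogue of Lemma 9 holds, with $C$ depending on $k$:

- For $d_A(e)\le1$, the left side of (5) is nonnegative.
- For $d_A(e)=2$, apply bound 1 or 2 of Proposition 3(b) to the two covered elements and any uncovered $z\in e$. Here $c_z\ge\frac1{4k}$ and $\pi_u,\pi_v\ge\frac1{4k^2}$.
- For $d_A(e)\ge3$, fix three covered elements of $e$. The exchanges that remove a set covering one of them have mass at most 3.

In Step 1 we now have $\mathbb E\,d=k\tau$. Take $I=\max\{\frac1k,\ \frac4k-\tau+\frac p{2k}\}$. Then $\frac14\mathbb E\,b(d)\le I\le\mathbb E\,b(d)$, so a suitable $t_e$ exists.

With $q=\Pr(d\ge3)$, we have
$$\Pr(d\le1)\le\mathbb E\max\{2-d,0\}\le2-k\tau+(k-2)q.$$
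Hence $\Pr(d=2)\ge k\tau-1-(k-1)q$, and $\mathbb E\,H(d)\ge\varphi(k\tau-1)-4q$. The recurrences (8) and (9) become
$$\tau'\ge\tau+\delta\Big(\frac4k-2\tau+\frac p{2k}-2\varepsilon\Big),\qquad p'=p+\delta\big(\varphi(k\tau-1)-4p-C\varepsilon\big).$$
For $\varepsilon=0$, their fixed point is
$$p^*=\frac{4\varphi}{16-\varphi},\qquad \tau^*=\frac2k+\frac{p^*}{4k}>\frac2k.$$
Since $4\delta\le1$ and $\varphi k\le1$, the quantity $\Delta$ again becomes at most $(1-\delta)\Delta+C\varepsilon\delta$ in each round. For sufficiently small $\varepsilon$, the argument of Section 5 gives a ratio below $k/2$. ∎
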